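\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\tr}{^{\top}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\dconv}{\xrightarrow{d}}

\begin{document}

\title{Bootstrap inference for panel data quantile regression with arbitrarily persistent regressors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies inference in panel quantile regression with fixed effects when the regressors are only known to be predetermined. They may contain lagged outcomes, unit roots, trends and breaks, and neither stationarity nor mixing is assumed. We construct a transformation of the quantile scores that removes the fixed effect: if the error densities have $s$ derivatives, the transformed scores have conditional mean $O(T^{-(s+1)/2})$ given the past. Random-weighted bootstrap confidence sets based on these scores have correct asymptotic coverage, uniformly over regressor processes, whenever $n/T^s\to0$. We also derive the power envelope at designs with an arbitrary exogenous regressor, and attain it under a regularity condition. The envelope is governed by the distance from the regressor to the set of martingales. At a unit root this distance is zero. No uniformly valid procedure then reaches the familiar rate $\sqrt n\,T$, and the optimal rate is $n^{1/4}T$.
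\end{abstract}

\section{Introduction}

Quantile regression with fixed effects (FE-QR), introduced by Koenker (2004), is the standard way to study how covariates move different parts of an outcome distribution when units differ in unobserved ways. Its justification requires long panels, and long panels are often macroeconomic or financial. Their regressors are lagged outcomes, valuation ratios, output or population. Such series respond to past shocks, revert slowly if at all, and trend.

The theory, in contrast, has been built for stationary and weakly dependent data. Kato, Galvao and Montes-Rojas (2012) and Galvao, Gu and Volgushev (2020) prove asymptotic normality when the number of units $n$ grows more slowly than the number of periods $T$. Galvao, Parker and Xiao (2021) show that a random-weighted bootstrap is consistent if $n(\log T)^4/T\to0$. Galvao and Kato (2016) reach $n\asymp T$ by smoothing the criterion. Most recently, Arellano, Higgins and Weidner (2026) and Chiang and Wu (2026) derive and correct the bias of the unsmoothed estimator, up to $n=o(T^3)$ for data that are i.i.d.\ over time. Chiang and Wu also treat stationary dependent panels with $n/T$ bounded, under conditions that exclude lagged dependent variables.

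The distance between theory and use is visible in Galvao, Parker and Xiao (2021). In their dynamic design, nominal 90\% percentile intervals cover between 65\% and 77\% of the time at $n=T=100$. In their application the regressors include log GDP, its square and log population. With persistent regressors a longer panel does not help. Proposition~\ref{prop:fail} below shows that at a unit root with feedback, the coverage of the percentile interval tends to zero however fast $T$ grows.

We develop inference that does not depend on the time series properties of the regressors. There are three main results.

First, we construct a quantile counterpart of the forward orthogonal deviations used in linear dynamic panels. The transformed score does not involve the fixed effect. Its conditional mean given the past is $O(T^{-(s+1)/2})$, where $s$ is the number of derivatives of the conditional error density (Theorem~\ref{thm:transform}). Every predetermined variable is therefore a valid instrument. The error density may change from period to period, randomly and without any pattern, within fixed bounds.

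Second, the resulting bootstrap confidence sets are uniformly valid whenever $n/T^s\to0$ (Theorem~\ref{thm:valid}). Under the smoothness assumed by Galvao, Parker and Xiao (2021) the condition is $n/T\to0$. One more derivative allows $n=o(T^2)$, and smooth densities allow any polynomial growth. With strong instruments we also obtain a correctly centered, asymptotically normal estimator (Theorem~\ref{thm:est}). In stationary panels it can be made to match the asymptotic variance of FE-QR.

Third, we determine the cost of this robustness. Consider a design with an exogenous regressor $x_t$ of arbitrary law, and let $f_t$ be the conditional error density at zero. The local power of every test that remains valid under feedback is bounded in terms of
\[
I_T=\frac{1}{\tau(1-\tau)}\,\min_{M\ \text{martingale}}\ \E\sum_{t=1}^Tf_t^2(x_t-M_t)^2 .
\]
Under a regularity condition our test attains the bound (Theorem~\ref{thm:env}). Thus, to first order, a fixed effect combined with unknown feedback absorbs every martingale component of the regressor. For a random walk $I_T=0$, and the optimal rate is $n^{1/4}T$ (Theorem~\ref{thm:unit}).

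The main obstacle is that a quantile score responds to the fixed effect through the unknown densities $f_t$. Without stationarity their average need not settle down, so there is no stable bias constant to estimate or to jackknife. We instead choose weights sequentially so that the realized response of a weighted score is \emph{exactly} one. Scores weighted in this way can be used to divide the fixed effect out of a polynomial, one degree at a time, while almost preserving a martingale property.

Two further lines of work are related to ours. The first concerns persistence. Koenker and Xiao (2004), Xiao (2009) and Lee (2016) study quantile regression with integrated or nearly integrated regressors in a single time series, where there are no incidental parameters. Phillips and Moon (1999) and Liao, Mei and Shi (2024) treat linear panels with models for the regressor dynamics. Galvao (2011) uses instruments in dynamic quantile panels. The rate $n^{1/4}T$ is known from unit root testing with incidental trends (Moon, Perron and Phillips, 2007).

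The second concerns moment conditions that are free of fixed effects. Forward deviations are due to Arellano and Bover (1995), and our quadratic moment is modeled on Ahn and Schmidt (1995). Bun and Kleibergen (2022) show the role of such moments near a unit root. The quantity $I_T$ is a quantile version of the bound of Chamberlain (1992) for sequential mean restrictions. Bonhomme, Dano and Graham (2025) characterize moments that are robust to feedback in likelihood models. Our construction borrows two ideas. One is to sample until a fixed amount of information has accrued (Haldane, 1945; Lai and Siegmund, 1983). The other is to remove nuisance bias order by order with separate pieces of data (Robins et al., 2008; Bonhomme, Jochmans and Weidner, 2024).

Section~\ref{sec:model} presents the model, Section~\ref{sec:boot} the procedures and Section~\ref{sec:asymp} the theory. Section~\ref{sec:concl} concludes, and the Appendix contains the proofs.

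\section{Quantile regression with fixed effects and feedback}\label{sec:model}

Fix $\tau\in(0,1)$ and consider
\begin{equation}\label{eq:model}
y_{it}=\alpha_i+x_{it}\tr\beta_0+e_{it},\qquad \P(e_{it}\le0\mid\F_{i,t-1})=\tau,\qquad i\le n,\ t\le T,
\end{equation}
with $x_{it}\in\R^p$. The information set $\F_{i,t-1}$ contains $\alpha_i$, the past of unit $i$ and the current regressor. Future regressors may depend on $e_{it}$ in any way. The parameters are specific to $\tau$, and no other quantile is modeled. Write $\psi_\tau(u)=\tau-\1\{u\le0\}$ and $\rho_\tau(u)=u\psi_\tau(u)$.

The FE-QR estimator minimizes $\sum_i\sum_t\rho_\tau(y_{it}-a_i-x_{it}\tr b)$. The bootstrap of Galvao, Parker and Xiao (2021) multiplies the contribution of unit $i$ by $\omega_i$. Throughout, the $\omega_i$ are i.i.d., nonnegative and independent of the data, with a fixed law of mean and variance one. As with the within estimator in linear panels, feedback to a persistent regressor biases each unit's score by an amount comparable to its standard deviation.

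\begin{proposition}[Failure of the standard procedure]\label{prop:fail}
Let $p=1$ and $x_{i,t+1}=x_{it}+v_{it}$. Let $(e_{it},v_{it})$ be i.i.d.\ over $i$ and $t$ with a fixed law such that $e_{it}$ is continuous, $\E v_{it}=0$, $\E v_{it}^4<\infty$ and $\E[v_{it}\psi_\tau(e_{it})]\ne0$. If $n,T\to\infty$ at any relative rate, the coverage of the random-weighted percentile interval based on FE-QR tends to zero.
\end{proposition}

The panel autoregression $y_{it}=y_{i,t-1}+v_{it}$ is a special case.

\section{Bootstrap}\label{sec:boot}

\subsection{A transformation that removes the fixed effects}

Choose an integer $s\ge1$ and a block length $m$, and set
\[
J=2s^2,\qquad h=m^{-1/2},\qquad T_1=T-Jm .
\]
The periods are divided into a pilot block $\{1,\dots,m\}$, a main sample $\T=\{m+1,\dots,T_1\}$, and consecutive terminal blocks $B_1,\dots,B_J$ of length $m$. Fix a unit, drop its index, and for a candidate slope $b$ let $r_t=y_t-x_t\tr b$.

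\begin{itemize}
\item[] Step 1. Let $\tilde a$ be the $\lceil\tau m\rceil$th smallest of $r_1,\dots,r_m$.

\item[] Step 2. For $t>m$, let $P_t$ be the polynomial of degree at most $s$ with
\[
P_t(v)=\psi_\tau(r_t-\tilde a-vh),\qquad v=0,1,\dots,s,
\]
and let $H_t=\1\{\tilde a<r_t\le\tilde a+h\}=P_t(0)-P_t(1)$.

\item[] Step 3. For $t\in B_j$, let $\nu_t$ be the number of periods from $t$ to the end of $B_j$, inclusive. Define recursively
\[
w_t=\min\Big\{\frac{\sqrt m}{\nu_t},\ 1-\sum_{u\in B_j,\,u<t}w_uH_u\Big\},\qquad\text{and put}\qquad G_j(v)=-\sum_{t\in B_j}w_tP_t(v).
\]

\item[] Step 4. For a polynomial $\varphi$, write $D\varphi(v)=\{\varphi(v)-\varphi(0)\}/v$. Starting from $\varphi_0=\varphi$, compute
\begin{equation}\label{eq:rec}
\varphi_j=\varphi_{j-1}-(D\varphi_{j-1})\,G_j,\quad j=1,\dots,J,\qquad\text{and set}\qquad\Lambda\varphi=\varphi_J(0).
\end{equation}
The transformed score is $\tilde\psi_t(b)=\Lambda P_t$, for $t\in\T$.
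\end{itemize}

Adding a constant to all $r_t$ leaves $\tilde\psi_t$ unchanged. When $s=1$ and $\sum_{B_1}w_uH_u=1$, the transformation is simply
\[
\tilde\psi_t=\psi_\tau(r_t-\tilde a)-H_t\sum_{u\in B_1}w_u\,\psi_\tau(r_u-\tilde a).
\]

To see why it works, take $b=\beta_0$ and let $\vartheta=(\alpha-\tilde a)/h$. Up to interpolation error, $P_t(\vartheta)$ and $G_j(\vartheta)$ have conditional mean zero. Hence $\varphi_j(\vartheta)$ is almost a martingale in $j$. Step 3 forces $G_j(1)-G_j(0)=1$ with high probability, whatever the densities are, so $G_j(v)$ is close to $G_j(0)+v$. Each round of \eqref{eq:rec} then lowers the degree of $\varphi_j$, apart from small terms. After $J$ rounds the polynomial is almost constant, and it can be evaluated without knowing $\vartheta$.

\subsection{Practical implementation}

\subsubsection*{Confidence sets}

Choose predetermined instruments $z_{it}\in\R^k$, for example $x_{it}$ minus its average over the pilot block. The linear moment is
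\[
U_i(b)=\sum_{t\in\T}z_{it}\,\tilde\psi_{it}(b).
\]
A second moment supplies power at unit roots. Let $m_0=\lfloor T/(4J+4)\rfloor$, and take the first four consecutive stretches of $(J+1)m_0$ periods. In each stretch, run Steps 1--4 with $m=m_0$ and an empty main sample, and compute $\tilde a+h\Lambda\varphi$ for $\varphi(v)=v$. This gives four estimates $\hat\alpha_i^{(1)},\dots,\hat\alpha_i^{(4)}$ of the fixed effect. Let
\[
Q_i(b)=m_0\big(\hat\alpha_i^{(1)}-\hat\alpha_i^{(3)}\big)\big(\hat\alpha_i^{(2)}-\hat\alpha_i^{(4)}\big),\quad\text{clipped to }[-T,T].
\]
Using generalized inverses if necessary, define
\[
S_U(b)=\Big(\sum_iU_iU_i\tr\Big)^{-1/2}\sum_iU_i,\qquad S_Q(b)=\Big(\sum_iQ_i^2\Big)^{-1/2}\sum_iQ_i .
\]
The bootstrap versions $S_U^\ast$ and $S_Q^\ast$ replace $\sum_iU_i$ and $\sum_iQ_i$ by $\sum_i(\omega_i-1)U_i$ and $\sum_i(\omega_i-1)Q_i$. Let $c^\ast(b)$ be the $1-\lambda$ quantile of $\max\{|S_U^\ast|,S_Q^\ast\}$ given the data. The confidence set, of Anderson--Rubin type, is
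\[
CS=\big\{b:\ \max\{|S_U(b)|,S_Q(b)\}\le c^\ast(b)\big\}.
\]

\subsubsection*{Point estimates and percentile intervals}

Suppose $k=p$, and put
\[
\bar x_i=x_{i1}+\sum_{t\in B_1}w_{it}H_{it}(x_{it}-x_{i1}),\qquad \hat\Gamma_i(b)=h^{-1}\sum_{t\in\T}z_{it}H_{it}(x_{it}-\bar x_i)\tr .
\]
An update on a group of units maps $b$ to $b+\{\sum_i\hat\Gamma_i(b)\}^{-1}\sum_iU_i(b)$, with sums over the group. Start from an initial estimate $b_0$ based on $o(n)$ units. Make $4s$ updates, each on a fresh group of $n'=\lfloor n/(4s\log n)\rfloor$ units. One more update, on all remaining units, gives $\hat\beta$. The bootstrap estimate $\hat\beta^\ast$ repeats this last update with the weights $\omega_i$ in both sums.

\section{Asymptotic validity and optimality}\label{sec:asymp}

\subsection{Basic assumptions}

We write $\|\cdot\|_q$ for the $L^q$ norm. The law of the data may change arbitrarily with $n$, but the constants $c_0,C_0>0$ are fixed. All conclusions are therefore uniform over the designs that satisfy the assumptions.

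\begin{itemize}
\item[(A0)] The units are independent. For each $i$ there is a filtration $(\F_{it})$ such that $\alpha_i$ is $\F_{i0}$-measurable, $(x_{it},z_{it})$ is $\F_{i,t-1}$-measurable and $e_{it}$ is $\F_{it}$-measurable.

\item[(A1)] Almost surely, $F_{it}(u)=\P(e_{it}\le u\mid\F_{i,t-1})$ satisfies $F_{it}(0)=\tau$. On $[-c_0,c_0]$ it has $s+1$ derivatives, all bounded by $C_0$, and $F_{it}'\ge c_0$. We write $f_{it}=F_{it}'(0)$.

\item[(A2)] The smallest eigenvalue of $n^{-1}\sum_i\sum_{t\in\T}\E z_{it}z_{it}\tr$ is at least $c_0$, and $\E(\sum_{t\in\T}|z_{it}|^2)^4\le C_0$ for every $i$.

\item[(A3)] $n\to\infty$, $\ nT/m^{s+1}\to0$ and $T/(C_0\log n)\le m\le m_0$.
\end{itemize}

For $s=1$, the smoothness in (A1) is that of Galvao, Parker and Xiao (2021). The quantile restriction is imposed given the past, as in dynamic and predictive models. Corollary~\ref{cor:serial} relaxes this.

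Condition (A2) prevents a few units from dominating. It only has to hold after the instruments are multiplied by some nonrandom invertible matrix. That matrix need not be known, because $CS$ and $\hat\beta$ are invariant to it. The condition holds automatically for a scalar instrument with values $\pm1$, such as the sign of $x_{it}-x_{i1}$. In that case \emph{nothing} is assumed about the law of the regressors.

With $m=m_0$, condition (A3) reads $n/T^s\to0$. Whenever $n/T^s\to0$, it can also be met with some $m=o(T)$.

\subsection{Asymptotic results}

\begin{theorem}[Removal of the fixed effects]\label{thm:transform}
Under (A0) and (A1), for all $i$, $t\in\T$ and $q\ge1$,
\[
\big\|\E[\tilde\psi_{it}(\beta_0)\mid\F_{i,t-1}]\big\|_q\le C\,m^{-(s+1)/2},\qquad \P\big\{\tilde\psi_{it}(\beta_0)\ne\psi_\tau(e_{it})\big\}\le C\,m^{-1/2},
\]
where $C$ depends only on $q$, $s$, $\tau$, $c_0$ and $C_0$.
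\end{theorem}

\begin{theorem}[Uniform validity of the bootstrap]\label{thm:valid}
Under (A0)--(A3), $S_U(\beta_0)\dconv N(0,I_k)$, $S_Q(\beta_0)\dconv N(0,1)$, and $\P(\beta_0\in CS)\to1-\lambda$.
\end{theorem}

At $b=\beta_0$ the residuals do not involve $x_{it}$. These two theorems and the next corollary therefore hold for endogenous regressors as well, however weak the instruments are.

To allow serially dependent scores, split the periods into the $L$ residue classes modulo $L$, each shortened to length $T'=\lfloor T/L\rfloor$. Compute the linear moment within each class with $m=\lfloor T'/(4J+4)\rfloor$, and let $U_i$ be the sum over classes.

\begin{corollary}[Serially dependent errors]\label{cor:serial}
Let the units be independent, and let each class have its own filtration as in (A0). Suppose the conditional law of $e_{it}$ given the past of that filtration is within total variation distance $\varepsilon_{it}$ of a predictable law satisfying (A1), where $\sum_{i,t}\E\varepsilon_{it}\to0$. Suppose that $\E(\sum_t|z_{it}|^2)^4\le C_0$, and that the smallest eigenvalue of $n^{-1}\sum_iU_iU_i\tr$ at $\beta_0$ exceeds $c_0$ with probability tending to one. If $L^4/n\to0$ and $nL^{s+1}/T^s\to0$, then $S_U(\beta_0)\dconv N(0,I_k)$.
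\end{corollary}

In the geometrically $\beta$-mixing model of Galvao, Parker and Xiao (2021), with $z_{it}$ proportional to $x_{it}$, the mean of $\varepsilon_{it}$ is at most twice the mixing coefficient at lag $L$. A multiple of $\log(nT)$ is then a suitable $L$. For quantile projections at a fixed horizon, one takes $L$ equal to the horizon.

Point estimation requires relevant instruments.

\begin{itemize}
\item[(E)] The units are identically distributed and $k=p$. For a nonrandom invertible matrix $A_n$, the vectors $\tilde x_{it}=A_n^{-1}(x_{it}-x_{i1})$ satisfy $\|\tilde x_{it}\|_q\le C_qT^{-1/2}$ for all $t$ and $q$. Whenever $A_n\tr(b-\beta_0)$ is bounded, the smallest singular value of
\[
\Gamma_n(b)=\E\sum_{t\in\T}z_{it}f_{it}(x_{it}-\bar x_i)\tr(A_n\tr)^{-1}
\]
is bounded away from zero. Finally, $A_n\tr(b_0-\beta_0)=O_p(1)$.
\end{itemize}

The matrix $A_n$ need not be known. It is of order $T^{1/2}$ for stationary regressors, $T$ for nearly integrated ones and $T^{3/2}$ for linear trends. The requirement on $b_0$ is weak. We show in the Appendix that quantile regression on a single unit meets it if $(\sum_tX_tX_t\tr)^{-1}=O_p(1)$, where $X_t=(T^{-1/2},\tilde x_{1t}\tr)\tr$.

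Call the instruments \emph{balanced} if $\|m^{-1/2}\sum_{t\in\T}z_{it}f_{it}\|_3\to0$.

\begin{theorem}[Estimation and percentile intervals]\label{thm:est}
Assume (A0)--(A3) and (E). Let $\hat\Sigma=(\sum_i\hat\Gamma_i)^{-1}(\sum_iU_iU_i\tr)(\sum_i\hat\Gamma_i\tr)^{-1}$, computed in the last update. For any nonrandom $a=a_n\ne0$,
\[
\frac{a\tr(\hat\beta-\beta_0)}{(a\tr\hat\Sigma a)^{1/2}}\dconv N(0,1).
\]
Conditionally on the data, in probability, $a\tr(\hat\beta^\ast-\hat\beta)/(a\tr\hat\Sigma a)^{1/2}$ has the same limit, so percentile intervals are asymptotically exact. If the instruments are balanced, then
\begin{equation}\label{eq:oracle}
\sqrt n\,A_n\tr(\hat\beta-\beta_0)=\Big(\E\sum_{t\in\T}z_{it}f_{it}\tilde x_{it}\tr\Big)^{-1}\frac1{\sqrt n}\sum_{i=1}^n\sum_{t\in\T}z_{it}\psi_\tau(e_{it})+o_p(1).
\end{equation}
\end{theorem}

\begin{remark}
In a stationary, geometrically mixing panel with bounded regressors, let $g_i$ be the density-weighted mean of $x_{it}$ for unit $i$. Take $m=o(T)$ and $z_{it}=T^{-1/2}(x_{it}-\hat g_i)$, where $\hat g_i$ is a bounded estimate from the pilot block with $\|\hat g_i-g_i\|_3=o(\sqrt{m/T})$. These instruments are balanced, and \eqref{eq:oracle} becomes the usual linear representation of FE-QR. In that case robustness has no first-order cost.
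\end{remark}

\subsection{Optimality}

We evaluate power at the following benchmark, which has no feedback.

\begin{itemize}
\item[(B)] The units are i.i.d.\ and $p=1$. The observed covariate process $(x_t,\sigma_t)_{t\le T}$ has any square integrable law with $c_0\le\sigma_t\le C_0$. Its natural filtration is $(\X_t)$. Further, $\alpha\sim N(0,1)$ and $e_t=\sigma_t\varepsilon_t$, where $\alpha,\varepsilon_1,\dots,\varepsilon_T$ and the covariate process are independent. The $\varepsilon_t$ have $\tau$-quantile zero and a fixed positive density $g$, with bounded derivatives of all orders and $\int\{(g'/g)^4+(g''/g)^2\}g<\infty$.
\end{itemize}

Call a sequence of tests of $\beta=b$ \emph{valid} if its limiting rejection probability is at most $\lambda$ along every sequence of designs of the following kind. The slope is $b$, and (A0)--(A1) hold with some fixed constants. The covariates are predetermined, and their law has density between $1/2$ and $3/2$ relative to the benchmark. Requiring validity only on this narrow class strengthens the bound below.

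For an $(\X_t)$-martingale $M$, define
\[
I(M)=\frac1{\tau(1-\tau)}\,\E\sum_{t=1}^Tf_t^2(x_t-M_t)^2,\qquad f_t=g(0)/\sigma_t .
\]
Let $M^\circ$ be the minimizer and $I_T=I(M^\circ)$. Write $\delta=\beta_0-b$, and let $\Phi$ be the standard normal distribution function.

\begin{theorem}[Power envelope]\label{thm:env}
Assume (B).

(a) Let $M$ be any martingale with $nT^2\delta^4\max_t\E[(x_t-M_t)^4+(M_t-M_1)^4]\to0$. The power of every valid test is at most
\[
\Phi\Big(\Phi^{-1}(\lambda)+|\delta|\sqrt{nI(M)}\Big)+o(1).
\]

(b) Suppose that $I_T>0$ and that, for every $q$,
\begin{equation}\label{eq:regular}
\max_t\big(\|x_t-x_1\|_q+\|M^\circ_t-x_1\|_q\big)\le C_q(I_T/T)^{1/2}.
\end{equation}
Let (A3) hold with $m=o(T)$, and let $0\le\delta\le C(nI_T)^{-1/2}$. Then (a) applies to $M^\circ$. The test that rejects when $S_U(b)>\Phi^{-1}(1-\lambda)$, with $z_t=f_t(x_t-M^\circ_t)$, is valid and attains the bound.
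\end{theorem}

\begin{remark}
If $f_t=f$ is constant, the optimal instrument needs only a forecast of the regressor. Let $\zeta_t=x_t-\E[(T-t)^{-1}\sum_{u>t}x_u\mid\X_t]$ and $\zeta_T=0$. Then
\[
x_t-M_t^\circ=\frac{T-t}{T-t+1}\zeta_t-\sum_{u<t}\frac{\zeta_u}{T-u+1},\qquad I_T=\frac{f^2}{\tau(1-\tau)}\sum_{t=1}^T\frac{T-t}{T-t+1}\E\zeta_t^2 .
\]
Indeed, the first expression sums to zero over $t$ and differs from $x_t$ by a martingale, and these two properties characterize the projection. For a linear trend, $I_T\asymp T^3$. For an AR(1) process started at zero, with i.i.d.\ innovations having all moments and root $0\le\rho\le1-c/T$, we get $I_T\asymp T/(1-\rho)$. Condition \eqref{eq:regular} holds in both cases. By Theorem~\ref{thm:valid}, a misspecified forecast satisfying (A2) can cost power but not coverage.
\end{remark}

For a random walk $I_T=0$, and the quadratic moment takes over.

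\begin{theorem}[The optimal rate at a unit root]\label{thm:unit}
Let the increments $v_{it}=x_{i,t+1}-x_{it}$ have uniformly bounded moments of every order and covariance matrix at least $c_0I_p$.

(a) Assume (B) with $\sigma_t=1$, $x_1=0$ and i.i.d.\ centered increments. If $n^{1/4}T|\delta|\to0$, the power of every valid test is at most $\lambda+o(1)$.

(b) Assume (A0), (A1) and (A3). Suppose that, given $\F_{i0}$, the pairs $(e_{it},v_{it})$ are i.i.d.\ over $t$ and $v_{it}$ is centered. The two components may be arbitrarily dependent. If $n^{1/4}T|\delta|\to\infty$ and $T|\delta|=O(1)$, then $\P(b\in CS)\to0$.
\end{theorem}

The condition $T|\delta|=O(1)$ leaves out only alternatives so distant that a single unit already detects them. Part (a) implies that any method which achieves the rate $\sqrt n\,T$ at an exogenous random walk must lose size control under some form of feedback.

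\section{Conclusion}\label{sec:concl}

Fixed effects can be removed from quantile scores to any order that the smoothness of the errors permits, without a model for the regressors. This gives bootstrap inference that is valid for stationary, dynamic, trending and integrated panels alike, including panels with many more units than periods. The price of allowing unknown feedback is the martingale part of the regressor.

Some limitations remain. We assume independent units and no time effects, and the density bounds in (A1) are uniform. The envelope is derived at designs without feedback, and other moments may add power at other designs. We have not determined the optimal rate for roots with $0<T(1-\rho)\to0$. The number of blocks was chosen to keep the proof short, and we have not studied finite sample performance.

\appendix
\section{Proofs}

Constants $c,C,C_q$ depend only on $\tau,s,k,p$, the constants in the assumptions and, where indicated, $q$. A quantity is \emph{negligible} if it is $O(m^{-a})$ for every $a$. For a polynomial, $|\varphi|$ is the sum of the absolute values of its coefficients. Write $\E_t=\E[\,\cdot\mid\F_t]$. The \emph{drift} of an adapted sum $\sum_t\xi_t$ is $\sum_t\E_{t-1}\xi_t$, and the rest is its \emph{martingale part}.

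We use the inequalities of Doob, Burkholder and Rosenthal (Hall and Heyde, 1980, Chapter 2). For martingale differences $\xi_t$ and $q\ge2$, they state that each of
\[
\Big\|\max_u\Big|\sum_{t\le u}\xi_t\Big|\Big\|_q,\qquad\Big\|\Big(\sum\xi_t^2\Big)^{1/2}\Big\|_q,\qquad\Big\|\Big(\sum\E_{t-1}\xi_t^2\Big)^{1/2}\Big\|_q+\Big(\sum\E|\xi_t|^q\Big)^{1/q}
\]
is bounded above and below by $\|\sum\xi_t\|_q$ times constants depending only on $q$.

Fix a unit and drop $i$. Put $d_t=(x_t-x_1)\tr(\beta_0-b)$ and absorb $x_1\tr(\beta_0-b)$ into $\alpha$, so that $r_t=\alpha+d_t+e_t$. The three lemmas below assume (A0), (A1) and
\begin{equation}\label{eq:local}
\|d_t\|_q\le C_q\,\varrho\,T^{-1/2}\quad\text{for all }t\text{ and }q,\qquad\text{where }0\le\varrho\le C.
\end{equation}
The case $b=\beta_0$ corresponds to $\varrho=0$.

Since $|P_t|\le C$ and $0\le w_t\le1$, we always have $|\Lambda\varphi|\le Cm^J|\varphi|$. Events of negligible probability therefore contribute negligibly to the moments of our statistics. Replacing $d_t$ by $d_t\1\{|d_t|\le c_0/4\}$ changes the residuals only on such an event. We may thus assume $|d_t|\le c_0/4$, and we take $m$ large enough that $sh\le c_0/4$. Let
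\[
\vartheta=(\alpha-\tilde a)/h,\qquad K=1+|\vartheta|,\qquad\G=\{|\tilde a-\alpha|\le c_0/2\},
\]
all of which are $\F_m$-measurable. Write $Y=O_\ast(a)$ if $\|Y\1_\G\|_q\le C_qa$ for every $q$.

\begin{lemma}[Pilot and one-step moments]\label{lem:one}
The probability of $\G^c$ is negligible and $K=O_\ast(1)$. For $t>m$ we have $DP_t=-H_t+N_t$, where $N_t$ is a polynomial of degree at most $s-1$ with $|N_t|\le C\1\{\tilde a<r_t\le\tilde a+sh\}$. On $\G$,
\begin{align}
&\E_{t-1}P_t(\vartheta)=f_td_t+O\big(d_t^2+K^{s+1}h^{s+1}\big),\label{eq:a}\\
&c_0h\le\E_{t-1}H_t\le C_0h,\qquad\E_{t-1}H_t=hf_t+O\big(Kh^2+h|d_t|\big),\label{eq:b}\\
&\E_{t-1}|N_t|\le Ch,\qquad|\E_{t-1}N_t|\le Ch^2,\label{eq:c}\\
&\E_{t-1}\{P_t(\vartheta)-\psi_\tau(e_t)\}^2\le CK^{2s}(Kh+|d_t|).\label{eq:d}
\end{align}
\end{lemma}

\begin{proof}
Let $0<uh\le c_0/2$. If $\tilde a>\alpha+uh$, then $\sum_{t\le m}(\1\{e_t\le uh-d_t\}-\tau)\le0$. The drift of this sum is at least $c_0u\sqrt m-C_0\sum_{t\le m}|d_t|$. Its martingale part and $\sum_{t\le m}|d_t|$ both have $L^q$ norm at most $C_q\sqrt m$. The lower tail is treated in the same way, so $\P(|\vartheta|>u)\le C_qu^{-q}$. This gives the first two claims.

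Newton's formula reads $P_t(v)=\sum_{j=0}^s\binom vj\Delta^jP_t(0)$, where $\Delta$ is the forward difference and $\Delta P_t(0)=-H_t$. Hence $N_t(v)=\sum_{j=2}^sv^{-1}\binom vj\Delta^jP_t(0)$. All differences vanish unless $r_t\in(\tilde a,\tilde a+sh]$.

The polynomial $\E_{t-1}P_t$ interpolates $v\mapsto\tau-F_t(h(v-\vartheta)-d_t)$ at $0,\dots,s$. On $\G$, the argument of $F_t$ stays in $[-c_0,c_0]$ on the convex hull of $\{0,s,\vartheta\}$. The Lagrange remainder at $v=\vartheta$ is therefore $O(K^{s+1}h^{s+1})$, which gives \eqref{eq:a}. A $j$th difference of $F_t$ with step $h$ is $O(h^j)$, and the mean value theorem gives \eqref{eq:b} and \eqref{eq:c}.

Finally, $P_t$ is the constant $\psi_\tau(e_t)$ unless $e_t$ lies in a predictable subinterval of $[-c_0,c_0]$ of length at most $(K+s)h+|d_t|$. Since $|P_t(\vartheta)|\le CK^s$, this gives \eqref{eq:d}.
\end{proof}

\begin{lemma}[Elimination]\label{lem:elim}
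For each $j$, $\sum_{B_j}w_tH_t=1$ outside an event of negligible probability, $\max_{B_j}w_t=O_\ast(h)$ and $|G_j|=O_\ast(1)$. For $\varphi$ of degree at most $s$ we have $D\varphi_j=\A_jD\varphi$, where the random linear maps $\A_j$ act on polynomials of degree at most $s-1$ and satisfy
\[
|\A_j|=O_\ast(1),\qquad|\A_j1|=O_\ast(h^{1/2})\ \ (j\ge1),\qquad|\A_J|=O_\ast(h^s).
\]
If $b=\beta_0$, these bounds also hold on $\G$ conditionally on $\F_{T_1}$, with the constants multiplied by $K^J$.
\end{lemma}

\begin{proof}
Work on $\G$ and put $\gamma_t=\sqrt m/\nu_t$. By induction,
\[
1-\sum_{u\in B_j,\,u\le t}w_uH_u=\Big(1-\sum_{u\in B_j,\,u\le t}\gamma_uH_u\Big)_+ .
\]
Let $B'=\{t\in B_j:\nu_t\ge e^{-3/c_0}m\}$. On $B'$ we have $\gamma_t\le Ch$. By \eqref{eq:b}, the drift of $\sum_{B'}\gamma_tH_t$ is at least $c_0\sum_{B'}1/\nu_t\ge2$ for large $m$. By Rosenthal's inequality, its martingale part has $L^q$ norm at most
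\[
C_q\{(mh^3)^{1/2}+(mh^{q+1})^{1/q}\}\le C_qh^{1/2}.
\]
So $\sum_{B'}\gamma_tH_t\ge1$ outside an event of negligible probability. When this holds, $\sum_{B_j}w_tH_t=1$ and $w_t=0$ off $B'$. As $w_t\le1$ always, the first two claims follow.

Write
\[
G_j(v)=G_j(0)+v+vR_j(v),\qquad R_j=\Big(\sum_{B_j}w_tH_t-1\Big)-\sum_{B_j}w_tN_t .
\]
The martingale part of $G_j(0)$ is $O_\ast(1)$. Its drift is at most $C\sum_{B_j}w_t(Kh+|d_t|)=O_\ast(1)$ in absolute value. By \eqref{eq:c}, $\sum w_tN_t$ has drift $O_\ast(h)$, and its martingale part is $O_\ast(h^{1/2})$ by the same Rosenthal bound as above. Thus $G_j(0)=O_\ast(1)$ and $|R_j|=O_\ast(h^{1/2})$.

For any polynomial $\pi$ we have $D(\pi G_j)=G_j(0)D\pi+\pi+R_j\pi$. Applying $D$ to \eqref{eq:rec} therefore gives
\[
D\varphi_j=-\{G_j(0)D+R_j\}\,D\varphi_{j-1}.
\]
Let $\A_j$ be the product of the first $j$ of these operators, with $\A_0$ the identity. H\"older's inequality gives $|\A_j|=O_\ast(1)$. Since $D1=0$, it also gives $|\A_j1|=O_\ast(h^{1/2})$ for $j\ge1$.

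Now expand $\A_J$ into $2^J$ products. Each factor $D$ lowers the degree by one and annihilates constants. Each factor $R_j$ raises the degree by at most $s-1$. A product with $l$ factors of the second kind therefore vanishes unless $(l+1)(s-1)\ge J-l$. With $J=2s^2$ this forces $l\ge2s$, so every surviving product is $O_\ast(h^s)$.

When $d_t\equiv0$, all these estimates hold given $\F_{T_1}$, and $K$ enters only through the drift of $G_j(0)$.
\end{proof}

Summing \eqref{eq:rec} at $v=\vartheta$ and using $\varphi_J(0)=\varphi_J(\vartheta)-\vartheta D\varphi_J(\vartheta)$ gives the identity
\begin{equation}\label{eq:id}
\Lambda\varphi=\varphi(\vartheta)-\sum_{j=1}^JD\varphi_{j-1}(\vartheta)\,G_j(\vartheta)-\vartheta\,D\varphi_J(\vartheta).
\end{equation}
Suppose $\varphi$ is $\F_{T_1}$-measurable. For $t\in B_j$, the factor $D\varphi_{j-1}(\vartheta)w_t$ is then $\F_{t-1}$-measurable. Hence, on $\G$,
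\begin{equation}\label{eq:cond}
\E_{T_1}\Lambda\varphi=\varphi(\vartheta)+\E_{T_1}\Big[\sum_{j=1}^JD\varphi_{j-1}(\vartheta)\,\bar G_j-\vartheta\,D\varphi_J(\vartheta)\Big],\qquad\bar G_j=\sum_{t\in B_j}w_t\E_{t-1}P_t(\vartheta).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:transform}]
The claims are trivial for bounded $m$. By \eqref{eq:a}, $|\bar G_j|\le CK^{s+1}h^{s+1}m\max_{B_j}w_t$ on $\G$. Identity \eqref{eq:cond} and the conditional bounds of Lemma~\ref{lem:elim} give
\[
|\E_{T_1}\Lambda P_t-P_t(\vartheta)|\le CK^Ch^s|DP_t|.
\]
Take $\E_{t-1}$. By \eqref{eq:b} and \eqref{eq:c}, $\E_{t-1}|DP_t|\le Ch$. With \eqref{eq:a} we obtain
\[
|\E_{t-1}\tilde\psi_t|\le CK^Ch^{s+1}\1_\G+Cm^J\1_{\G^c},
\]
and Lemma~\ref{lem:one} gives the first claim. The map $\Lambda$ fixes constants, so the second claim follows from the last paragraph of the proof of Lemma~\ref{lem:one}.
\end{proof}

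For the next lemma, put
\[
\ell=T/m,\qquad Z^2=\sum_\T|z_t|^2,\qquad U^0=\sum_\T z_t\psi_\tau(e_t),\qquad W=h\sum_\T z_tf_t,\qquad\bar d=\sum_{B_1}w_tH_td_t .
\]

\begin{lemma}[The linear moment]\label{lem:U}
Suppose also that $\|Z\|_8\le C$ and $\ell\le C\log m$. Then $\bar d=O_\ast(\varrho T^{-1/2})$ and
\begin{itemize}
\item[(i)] $\|U\|_4\le C\ell^{1/2}$;
\item[(ii)] $\E U=\E\sum_\T z_tf_t(d_t-\bar d)+O(\varrho h^{1/4}+\ell^{1/2}h^s)$;
\item[(iii)] $\|\E_{T_1}U-U^0\|_2\le C(\varrho+h^{1/4})$;
\item[(iv)] $\|U-U^0\|_2\le C(\varrho+h^{1/4}+\|W\|_3)$.
\end{itemize}
\end{lemma}

\begin{proof}
All norms below are taken on $\G$, whose complement contributes negligibly. Since $\sum_{B_1}w_tH_t\le1$, Jensen's inequality and \eqref{eq:b} give
\begin{equation}\label{eq:jensen}
\|\bar d\|_q^q\le C_0h\,\E\Big[\1_\G\sum_{B_1}w_t|d_t|^q\Big]\le C_q(\varrho T^{-1/2})^q .
\end{equation}
By linearity $U=\Lambda\varphi$ coordinatewise, with $\varphi=\sum_\T z_tP_t$. We repeatedly use $\sum|z_t|\le\sqrt T\,Z$, which implies $\|W\|_8\le C\ell^{1/2}$.

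Consider $\sum z_t(H_t-hf_t)$ and $\sum z_tN_t$. By \eqref{eq:b} and \eqref{eq:c}, their drifts have $L^6$ norm $O(\ell^{1/2}h)$. Their martingale parts have $L^2$ norm $O(h^{1/2})$ and, by Burkholder's inequality, $L^6$ norm $O(1)$. Interpolating between $L^2$ and $L^6$,
\begin{equation}\label{eq:Dphi}
\Big\|\sum_\T z_t(H_t-hf_t)\Big\|_3\le Ch^{1/4},\qquad\|D\varphi+W\|_3\le Ch^{1/4},\qquad\|D\varphi\|_6\le C\ell^{1/2}.
\end{equation}
The martingale part of $\varphi(0)$ is bounded in $L^6$, and its drift is at most $C\sum|z_t|(Kh+|d_t|)$. So $\|\varphi(0)\|_6\le C\ell^{1/2}$. Since $\Lambda\varphi=\varphi(0)-\sum_jD\varphi_{j-1}(0)G_j(0)$, Lemma~\ref{lem:elim} gives (i).

By \eqref{eq:d}, the martingale part of $\varphi(\vartheta)-U^0$ has second moment at most $C\E[Z^2K^{2s}(Kh+\max_t|d_t|)]$. This is $O(h^{1/2})$, because $\|\max_t|d_t|\|_{16}\le CT^{-7/16}$. By \eqref{eq:a}, the drift equals $\sum z_tf_td_t$ up to an $L^2$ error $O(\varrho h+\ell^{1/2}h^s)$. Thus
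\begin{equation}\label{eq:phi}
\|\varphi(\vartheta)-U^0\|_2\le C(\varrho+h^{1/4}),\qquad\E[\1_\G\varphi(\vartheta)]=\E\sum_\T z_tf_td_t+O(\varrho h+\ell^{1/2}h^s).
\end{equation}
By \eqref{eq:id} and Lemma~\ref{lem:elim}, $\|U-\varphi(\vartheta)\|_2\le C\|D\varphi\|_3$. Together with \eqref{eq:Dphi} and \eqref{eq:phi}, this proves (iv).

Next, \eqref{eq:a} gives
\[
\bar G_j=\sum_{B_j}w_tf_td_t+O_\ast(h^s+\varrho h\ell^{-1}),\qquad\sum_{B_j}w_tf_td_t=O_\ast(\varrho\ell^{-1/2}).
\]
The bracket in \eqref{eq:cond} therefore has $L^2$ norm $O(\varrho+\ell^{1/2}h^s)$, which with \eqref{eq:phi} proves (iii).

For $j\ge1$, the polynomial $D\varphi_j=-W\A_j1+\A_j(D\varphi+W)$ has $L^2$ norm $O(h^{1/4})$. Hence the expectation of the bracket in \eqref{eq:cond} is
\[
-\E\Big[\1_\G\sum_\T z_tf_t\cdot\sum_{u\in B_1}w_u\,hf_u\,d_u\Big]+O(\varrho h^{1/4}+\ell^{1/2}h^s).
\]
By \eqref{eq:b}, replacing $hf_u$ with $H_u$ changes this expectation by $O(\varrho h)$. Adding \eqref{eq:phi} proves (ii).
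\end{proof}

Under (A3) we have $n\le m^s$ eventually. Thus $\ell\le C\log m$, $\ \ell^2/n\to0$ and $\ell^{1/2}h^s=o(n^{-1/2})$, and negligible terms remain so after multiplication by $n$.

\begin{proof}[Proof of Theorem~\ref{thm:valid}]
Apply Lemma~\ref{lem:U} with $\varrho=0$. Uniformly in $i$, $\E U_i=o(n^{-1/2})$ and $\E|U_i|^4\le C\ell^2$. Since $\Var(U_i)\ge\Var(\E_{T_1}U_i)$ and $\Var(U_i^0)=\tau(1-\tau)\sum_\T\E z_{it}z_{it}\tr$, part (iii) and (A2) show that $n^{-1}\sum_i\Var(U_i)\ge cI_k$.

We now obtain the same three properties for $Q_i$. For stretch $j$, let $\epsilon_j=\sqrt{m_0}(\hat\alpha^{(j)}-\alpha)\1_\G$, where $\G$ is the event belonging to that stretch. Then $\epsilon_j=(\Lambda\varphi-\vartheta)\1_\G$ with $\varphi(v)=v$ and $D\varphi=1$. Conditions (A0) and (A1) hold given the information at the start of the stretch, and the rest of this paragraph is conditional on that information, with $h=m_0^{-1/2}$. By \eqref{eq:id}, \eqref{eq:cond} and Lemma~\ref{lem:elim}, $\epsilon_j$ has mean $O(h^s)$ and bounded moments of all orders. Using also \eqref{eq:a} and \eqref{eq:d}, $\epsilon_j$ is within $O(h^{1/2})$ in $L^2$ of $\1_\G\sum_{B_1}w_t\psi_\tau(e_t)$. Moreover,
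\[
1-o(1)=\E\Big[\1_\G\sum_{B_1}w_tH_t\Big]\le C_0h\,\E\Big[\1_\G\sum_{B_1}w_t\Big]\le C_0\Big(\E\Big[\1_\G\sum_{B_1}w_t^2\Big]\Big)^{1/2}.
\]
So the conditional variance of $\epsilon_j$ is at least $c$.

Outside an event of negligible probability, $Q=(\epsilon_1-\epsilon_3)(\epsilon_2-\epsilon_4)$, and $|Q|\le T$ always. The product involves only terms $\epsilon_j\epsilon_{j'}$ with $j\ne j'$. Hence $\E Q=O(T^{-s/2})=o(n^{-1/2})$, and $\E Q^4\le C$. Conditioning on the start of the fourth stretch and then of the third gives $\E Q^2\ge c^2-o(1)$.

Standardize $\sum_iU_i$ and $\sum_iQ_i$ by their own variances, and pass to a subsequence along which their cross-covariance converges. The sample second moments of $(U_i,Q_i)$ differ from their means by $O_p(\ell/\sqrt n)=o_p(1)$. By Lyapunov's theorem, $(S_U,S_Q)$ converges to a centered Gaussian vector $(N_U,N_Q)$ with identity diagonal blocks.

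Given the data, $(S_U^\ast,S_Q^\ast)$ is a weighted sum of the i.i.d.\ variables $\omega_i-1$. Its covariance matrix converges in probability to that of $(N_U,N_Q)$, and its largest coefficient is $O_p(\ell^{1/2}n^{-1/4})=o_p(1)$. By Lindeberg's theorem it has the same limit, in probability. The distribution function of $\max\{|N_U|,N_Q\}$ is continuous, and strictly increasing on $(0,\infty)$. So $c^\ast(\beta_0)$ converges in probability to its $1-\lambda$ quantile. Every subsequence has a further subsequence of this kind, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:serial}]
Within each class, use independent auxiliary randomness to couple $e_{it}$ maximally, given the past, with a variable $e'_{it}$ that has the stated predictable law. The $e'_{it}$ satisfy (A0) and (A1) for the enlarged filtration of the class. With probability at least $1-\sum\E\varepsilon_{it}$ they all equal the $e_{it}$, so we may compute $U_i$ from them. Theorem~\ref{thm:transform} gives $|\E U_i|\le C\sqrt T(L/T)^{(s+1)/2}=o(n^{-1/2})$. Lemma~\ref{lem:U}(i), applied to each class, gives $\|U_i\|_4\le CL$. As $L^4/n\to0$, the sample second moment matrix differs from its mean by $o_p(1)$. The smallest eigenvalue of that mean is therefore eventually at least $c_0/2$, and Lyapunov's theorem applies.
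\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:est}]
The procedure is equivariant under linear reparametrization, so take $A_n=I_p$. Fix a nonrandom $b$ with $\theta=\beta_0-b$ bounded. Then \eqref{eq:local} holds with $\varrho=|\theta|$. We have
\[
\hat\Gamma-\sum_\T z_tf_t(x_t-\bar x)\tr=h^{-1}\sum_\T z_t(H_t-hf_t)\tilde x_t\tr-\sum_\T z_t(H_t-hf_t)\cdot h^{-1}(\bar x-x_1)\tr .
\]
On $\G$, the first term has drift $O(h)$ in $L^2$ by \eqref{eq:b}. Its martingale part has second moment at most $Ch^{-1}\E[Z^2\max_t|\tilde x_t|^2]\le Ch^{-1}T^{-7/8}\le Ch^{3/4}$. The argument for \eqref{eq:jensen} gives $\bar x-x_1=O_\ast(T^{-1/2})$, so by \eqref{eq:Dphi} the second term has $L^2$ norm $O(h^{1/4})$. Hence
\[
\|\hat\Gamma\|_2\le C,\qquad\E\hat\Gamma=\Gamma_n(b)+O(h^{1/4}).
\]
By Lemma~\ref{lem:U}, $\xi_i=U_i-\hat\Gamma_i\theta$ has mean $O(|\theta|h^{1/4})+o(n^{-1/2})$ and second moment $O(\ell)$.

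The error after an update is exactly $(\sum_i\hat\Gamma_i)^{-1}\sum_i\xi_i$. For a group of $n'$ units it is therefore
\[
O_p\big(|\theta|h^{1/4}+(\ell/n')^{1/2}\big),
\]
uniformly over bounded $\theta$. The groups are independent, so this bound can be iterated by conditioning. After $4s$ updates, $|\theta|=O_p(h^s+n^{-1/2}\log n)=O_p(n^{-1/2}\log n)$.

Condition on this iterate. The last update uses $n_1=n-o(n)$ units. Since $\sqrt n|\theta|h^{1/4}\to0$ in probability and the average of the $\hat\Gamma_i$ is $\E\hat\Gamma+O_p(n^{-1/2})$,
\begin{equation}\label{eq:lin}
\sqrt{n_1}(\hat\beta-\beta_0)=(\E\hat\Gamma)^{-1}n_1^{-1/2}\sum_i(U_i-\E U_i)+o_p(1).
\end{equation}
Lemma~\ref{lem:U} gives $\Var(U_i)\ge cI_p$, $\E U_i=o(1)$ and $\E|U_i|^4\le C\ell^2$. The normal limit follows as in the proof of Theorem~\ref{thm:valid}. For the bootstrap,
\[
\hat\beta^\ast-\hat\beta=\Big(\sum_i\omega_i\hat\Gamma_i\Big)^{-1}\sum_i(\omega_i-1)\{U_i-\hat\Gamma_i(\hat\beta-b)\}.
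\]
Here $\sum_i(\omega_i-1)\hat\Gamma_i=O_p(\sqrt n)$ and $\hat\beta-b=o_p(1)$. So \eqref{eq:lin} holds for $\hat\beta^\ast-\hat\beta$ with summands $(\omega_i-1)U_i$, and Lindeberg's theorem applies as before.

If the instruments are balanced, Lemma~\ref{lem:U}(iv) lets us replace $U_i-\E U_i$ by $U_i^0$ in \eqref{eq:lin}. Also, $\Gamma_n(b)$ differs from $\E\sum z_tf_t\tilde x_t\tr$ by $\E[Wh^{-1}(\bar x-x_1)\tr]=o(1)$. Adding back the $o(n)$ omitted units gives \eqref{eq:oracle}.

It remains to justify the single-unit initial estimate mentioned after (E). We have
\[
\rho_\tau(e_t-u)-\rho_\tau(e_t)=-u\psi_\tau(e_t)+\int_0^u(\1\{e_t\le v\}-\1\{e_t\le0\})\,dv .
\]
For predictable $u$, the integral has conditional mean $f_tu^2/2+O(|u|^3)$ and conditional second moment $O(|u|^3)$. Since $\sum\E|X_t|^3\to0$, the centered criterion at a fixed local parameter $\gamma$ equals
\[
-\gamma\tr\sum_tX_t\psi_\tau(e_t)+\tfrac12\gamma\tr\sum_tf_tX_tX_t\tr\gamma+o_p(1).
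\]
The coefficients of this quadratic and the inverse of its Hessian are $O_p(1)$. By convexity the approximation is uniform on compact sets, and the minimizer is $O_p(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:env}]
(a) By passing to subsequences we may assume that $n\delta^2I(M)$ has a finite limit $\mathcal I$, since otherwise there is nothing to prove. Put $u_t=\delta(x_t-M_t)$. Under the benchmark law $P$ of one unit,
\[
r_t=y_t-x_tb=\alpha+\delta M_t+(u_t+e_t).
\]
We first remove $u_t$ at the smallest possible cost in likelihood. We then imitate $\delta M_t$ by feedback, at no first-order cost.

\emph{Step 1.} Fix a small $\eta>0$. Let $\kappa$ be smooth and nonincreasing, equal to one on $(-\infty,-\eta]$ and to zero on $[\eta,\infty)$. Let $p_t$ be the density of $u_t+e_t$ given the covariates. If $|u_t|\le\eta$, define
\[
g_t=p_t\cdot\Big\{1+a_t\Big(\kappa-\int\kappa p_t\Big)\Big\},\qquad a_t=\frac{\tau-\int_{-\infty}^0p_t}{\Cov_{p_t}(\kappa,\1_{(-\infty,0]})}=\frac{f_tu_t}{\tau(1-\tau)}\{1+O(\eta)\}.
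\]
Otherwise let $g_t$ be the density of $e_t$. In both cases $g_t$ is positive and $\X_t$-measurable, and has $\tau$-quantile zero. It satisfies (A1) and the integrability condition in (B), with constants depending on $\eta$. Let $P'$ be the law under which $r_t=\alpha+\delta M_t+\tilde e_t$, where the $\tilde e_t$ are independent with densities $g_t$ given $\alpha$ and the covariates.

The moment condition implies $\max_{i,t}|u_{it}|\to0$ in probability. Under $P^n$ and given the covariates, $\log(dP'^n/dP^n)$ is then a sum of terms $\log(1+\xi_{it})$, where the $\xi_{it}$ are independent, centered and uniformly small. Let $V_n$ be the sum of their variances over the pairs with $|u_{it}|\le\eta$. Then
\[
\E V_n\le(1+C\eta)n\delta^2I(M),\qquad\Var(V_n)\le CnT^2\max_t\E u_t^4\to0 .
\]
Along a further subsequence, the log likelihood ratio thus converges to $N(-V/2,V)$ with $V\le(1+C\eta)\mathcal I$. By the Neyman--Pearson lemma, a test of limiting level $\lambda$ under $P'^n$ has limiting power at most $\Phi(\Phi^{-1}(\lambda)+\sqrt V)$ under $P^n$.

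\emph{Step 2.} We show that every valid test has limiting level $\lambda$ under $P'^n$. Let
\[
\alpha'=\alpha+\delta M_T,\qquad e'_t=r_t-\alpha'\quad(t\ge1),\qquad e'_0=\delta M_1-\alpha' .
\]
Put $M_0=M_1$, let $g_0$ be the standard normal density, and set $\mu_t=\delta(M_T-M_t)$. Under $P'$, given $\X_T$, the vector $(e'_0,\dots,e'_T)$ has density $\prod_tg_t(e'_t+\mu_t)$. Let $P_0$ be the law with the same covariate distribution and conditional density $\prod_tg_t(e'_t)$. Norms and expectations in this step are under $P_0$. By assumption,
\[
\Delta_n:=\E\Big(\sum_t\mu_t^2\Big)^2=o(1/n).
\]
With $l_t=(g_t'/g_t)(e'_t)$, summation by parts gives
\[
Y:=\sum_{t=0}^T\mu_tl_t=\sum_{j=2}^T\xi_j,\qquad\xi_j=\delta(M_j-M_{j-1})\sum_{t<j}l_t .
\]
Given $\X_T$ the $l_t$ are independent and centered, so $\E Y^4\le C\Delta_n$.

Consider the second derivative of $\theta\mapsto\prod_t\sqrt{g_t}(e'_t+\theta\mu_t)$ in $L^2(\R^{T+1})$. Its diagonal terms have norms at most $C\mu_t^2$. Its off-diagonal terms, grouped by unordered pairs of indices, have norms at most $C|\mu_t\mu_{t'}|$ and are orthogonal, because $\int\sqrt{g_t}(\sqrt{g_t})'=0$. Its norm is thus at most $C\sum\mu_t^2$, and Taylor's formula yields
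\begin{equation}\label{eq:hell}
\big\|\sqrt{dP'/dP_0}-1-Y/2\big\|_2^2\le C\Delta_n .
\end{equation}

Let $\mathcal H_j=\sigma(\X_j,e'_0,\dots,e'_j)$. Under $P_0$, the law of $(e'_0,\dots,e'_j)$ given $\X_T$ depends only on $\X_j$. Hence $M$ is also an $(\mathcal H_j)$-martingale, and $\E[\xi_j\mid\mathcal H_{j-1}]=0$. Let $\xi'_j$ be $\xi_j\1\{|\xi_j|\le1/8\}$ minus its conditional mean given $\mathcal H_{j-1}$. Let $Y'_j$ be the partial sums of the $\xi'_j$, stopped when their absolute value first exceeds $1/4$. Then $|Y'_T|\le1/2$.

By Rosenthal's inequality, used in both directions, $\sum\E\xi_j^4\le C\Delta_n$ and $\E\bar Y^4\le C\Delta_n$, where $\bar Y=\max_j|\sum_{u\le j}\xi'_u|$. Truncation changes $Y$ by at most $64\sum\E\xi_j^4$ in mean square. Stopping changes it by at most $4\E[\bar Y^2\1\{\bar Y>1/4\}]\le64\E\bar Y^4$. Therefore
\[
\|Y-Y'_T\|_2^2+\E(Y'_T)^4\le C\Delta_n .
\]
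Define $dP''=(1+Y'_T)\,dP_0$. The last display shows that \eqref{eq:hell} also holds with $P''$ in place of $P'$. The squared Hellinger distance between $P'$ and $P''$ is thus $o(1/n)$, and the total variation distance between their $n$-fold products tends to zero.

Finally we check that $P''$ is a null design. Let $\F_{t-1}=\sigma(\X_t,e'_0,\dots,e'_{t-1})$, which contains $\alpha'$. The density of $P''$ on $\mathcal H_t=\F_{t-1}\vee\sigma(e'_t)$ is $1+Y'_t$, and this is $\F_{t-1}$-measurable. So $e'_t$ still has conditional density $g_t$ given $\F_{t-1}$. Hence $y_t=\alpha'+x_tb+e'_t$ satisfies (A0) and (A1), and the covariate law has density in $[1/2,3/2]$. A valid test therefore has limiting level $\lambda$ under $P''^n$, and so under $P'^n$. Letting $\eta\downarrow0$ in Step 1 proves (a).

(b) By \eqref{eq:regular}, the quantity in the moment condition of (a) is $O(1/n)$ for $M^\circ$. Perturbing $M^\circ$ by the martingale $\E[\xi\mid\X_t]$, for an arbitrary square integrable $\X_T$-measurable $\xi$, gives the first-order condition
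\begin{equation}\label{eq:foc}
\sum_{t=1}^Tf_t^2(x_t-M^\circ_t)=0\quad\text{almost surely}.
\end{equation}
Normalize $z_t=f_t(x_t-M_t^\circ)/\sqrt{I_T}$. Then $\|z_t\|_q\le C_qT^{-1/2}$. Only $O(m)=o(T)$ periods lie outside $\T$, so $\E\sum_\T z_t^2\to\tau(1-\tau)$. Thus (A2) holds under every covariate law with density in $[1/2,3/2]$, and the test is valid by Theorem~\ref{thm:valid}.

By \eqref{eq:foc}, $W=-h\sum_{t\notin\T}z_tf_t$, so $\|W\|_3\le C\sqrt{m/T}\to0$. The martingale property and \eqref{eq:foc} give $\E\sum_{t\le T}z_tf_t(M_t^\circ-x_1)=0$, and hence
\[
\E\sum_{t\le T}z_tf_t(x_t-x_1)=\tau(1-\tau)\sqrt{I_T}.
\]
Apply Lemma~\ref{lem:U} with $\varrho=O(n^{-1/2})$. The term involving $\bar d$ and the periods outside $\T$ contribute $o(n^{-1/2})$ to the mean. So
\[
\sqrt n\,\E U=\tau(1-\tau)\,\delta\sqrt{nI_T}+o(1),\qquad\Var(U)\to\tau^2(1-\tau)^2 .
\]
Lyapunov's theorem gives $S_U(b)-\delta\sqrt{nI_T}\dconv N(0,1)$, which proves (b).
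\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unit}]
For (a), take $M=x$ in Theorem~\ref{thm:env}(a). Then $I(M)=0$, and the moment condition holds because $nT^4\delta^4\to0$.

For (b), let $T_0=(J+1)m_0$, and let $\xi_j$ be the sum of $\delta\tr v_t$ over stretch $j$. By location equivariance,
\[
\hat\alpha^{(j)}=\alpha+\xi_1+\dots+\xi_{j-1}+\eta_j,
\]
where $\eta_j$ is one and the same function of the pairs $(e_t,v_t)$ in stretch $j$. Condition \eqref{eq:local} holds within each stretch because $T|\delta|=O(1)$. By \eqref{eq:id} and Lemmas~\ref{lem:one} and~\ref{lem:elim}, clipping $\eta_j$ to $[-1,1]$ changes it only with negligible probability. After clipping, $\sqrt{m_0}\,\eta_j$ has bounded moments of all orders, as does $\sqrt{m_0}\,\xi_j$. Outside an event of negligible probability,
\[
Q=m_0(\xi_1+\xi_2+\eta_3-\eta_1)(\xi_2+\xi_3+\eta_4-\eta_2).
\]
Given $\F_0$, the pairs $(\xi_j,\eta_j)$ are i.i.d.\ and both factors are centered. The conditional mean of the right side is therefore
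\[
m_0\{\Var(\xi_2)-\Cov(\xi_2,\eta_2)+\Cov(\eta_3,\xi_3)\}=m_0\Var(\xi_2).
\]
The two feedback terms cancel exactly. Up to a negligible error, $\E Q\ge c_0m_0T_0|\delta|^2\ge cT^2|\delta|^2$, while $\E Q^2\le C$. As $\sqrt n\,T^2|\delta|^2\to\infty$, we get $S_Q(b)\to\infty$ in probability. By Markov's inequality $c^\ast(b)\le\{(k+1)/\lambda\}^{1/2}$, and (b) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fail}]
We use the rank score form of the profiled criterion, as in Chiang and Wu (2026). Let $k_t$ be the rank of $e_t$ within the unit, and let $a_t=\tau-\min\{1,(\tau T-k_t+1)_+\}$. The convex function $b\mapsto\min_a\sum_t\rho_\tau(y_t-a-x_tb)$ has derivative $-TS$ at $\beta_0$, where $S=T^{-1}\sum_tx_ta_t$. Since $\sum_ta_t=0$, we may take $x_1=0$.

The differences $a_t-\psi_\tau(e_t)$ all have the same sign, so
\[
\sum_t|a_t-\psi_\tau(e_t)|=\Big|\sum_t\psi_\tau(e_t)\Big|.
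\]
This has two consequences. First, $|S|\le T^{-1}|\sum x_t\psi_\tau(e_t)|+T^{-1}\max|x_t|\,|\sum\psi_\tau(e_t)|$, so $\E S^2\le C$. Second, $\E|a_1-\psi_\tau(e_1)|\to0$. By exchangeability and $\sum a_t=0$, we have $\E[v_ua_t]=-\E[v_1a_1]/(T-1)$ for $u\ne t$. Hence
\[
\E S=-\tfrac12\E[v_1a_1]\to-\tfrac12\E[v_1\psi_\tau(e_1)]\ne0 .
\]
The average $n^{-1}\sum_i\omega_iS_i$ converges in probability to this nonzero constant. By convexity, the bootstrap probability that the weighted estimate lies strictly on one fixed side of $\beta_0$ tends to one. Both ends of the percentile interval then lie on that side.
\end{proof}

\section*{References}
\begingroup\small
\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Ahn, S.~C. and P.~Schmidt (1995). Efficient estimation of models for dynamic panel data. \emph{Journal of Econometrics} 68, 5--27.

Arellano, M. and O.~Bover (1995). Another look at the instrumental variable estimation of error-components models. \emph{Journal of Econometrics} 68, 29--51.

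Arellano, M., A.~Higgins and M.~Weidner (2026). Quantile methods in large panels with fixed effects. arXiv:2610.38665.

Bonhomme, S., K.~Dano and B.~S. Graham (2025). Moment restrictions for nonlinear panel data models with feedback. Working paper.

Bonhomme, S., K.~Jochmans and M.~Weidner (2024). A Neyman-orthogonalization approach to the incidental parameter problem. Working paper.

Bun, M.~J.~G. and F.~Kleibergen (2022). Identification robust inference for moments-based analysis of linear dynamic panel data models. \emph{Econometric Theory} 38, 689--751.

Chamberlain, G. (1992). Comment: Sequential moment restrictions in panel data. \emph{Journal of Business \& Economic Statistics} 10, 20--26.

Chiang, H.~D. and W.~B. Wu (2026). Bias correction and inference for panel quantile regression. arXiv:2610.36443.

Galvao, A.~F. (2011). Quantile regression for dynamic panel data with fixed effects. \emph{Journal of Econometrics} 164, 142--157.

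Galvao, A.~F., J.~Gu and S.~Volgushev (2020). On the unbiased asymptotic normality of quantile regression with fixed effects. \emph{Journal of Econometrics} 218, 178--215.

Galvao, A.~F. and K.~Kato (2016). Smoothed quantile regression for panel data. \emph{Journal of Econometrics} 193, 92--112.

Galvao, A.~F., T.~Parker and Z.~Xiao (2021). Bootstrap inference for panel data quantile regression. arXiv:2111.03626.

Haldane, J.~B.~S. (1945). On a method of estimating frequencies. \emph{Biometrika} 33, 222--225.

Hall, P. and C.~C. Heyde (1980). \emph{Martingale Limit Theory and Its Application}. Academic Press.

Kato, K., A.~F. Galvao and G.~Montes-Rojas (2012). Asymptotics for panel quantile regression models with individual effects. \emph{Journal of Econometrics} 170, 76--91.

Koenker, R. (2004). Quantile regression for longitudinal data. \emph{Journal of Multivariate Analysis} 91, 74--89.

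Koenker, R. and Z.~Xiao (2004). Unit root quantile autoregression inference. \emph{Journal of the American Statistical Association} 99, 775--787.

Lai, T.~L. and D.~Siegmund (1983). Fixed accuracy estimation of an autoregressive parameter. \emph{Annals of Statistics} 11, 478--485.

Lee, J.~H. (2016). Predictive quantile regression with persistent covariates: IVX-QR approach. \emph{Journal of Econometrics} 192, 105--118.

Liao, C., Z.~Mei and Z.~Shi (2024). Nickell meets Stambaugh: A tale of two biases in panel predictive regressions. Working paper.

Moon, H.~R., B.~Perron and P.~C.~B. Phillips (2007). Incidental trends and the power of panel unit root tests. \emph{Journal of Econometrics} 141, 416--459.

Phillips, P.~C.~B. and H.~R. Moon (1999). Linear regression limit theory for nonstationary panel data. \emph{Econometrica} 67, 1057--1111.

Robins, J., L.~Li, E.~Tchetgen and A.~van der Vaart (2008). Higher order influence functions and minimax estimation of nonlinear functionals. In \emph{Probability and Statistics: Essays in Honor of David A. Freedman}, 335--421. Institute of Mathematical Statistics.

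Xiao, Z. (2009). Quantile cointegrating regression. \emph{Journal of Econometrics} 150, 248--260.

\endgroup
\end{document}
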